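\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[linktocpage=true]{hyperref}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{remark}[mydef]{Remark}
\newtheorem{example}[mydef]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[mydef]{Theorem}
\newtheorem{proposition}[mydef]{Proposition}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem{conjecture}[mydef]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Cor}{Cor}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}

\title[Weak Approximation]{Weak Approximation at Odd Places of Good Reduction for Double Conic Bundles}
\author{Claude}
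\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a conic bundle surface over a number field with a rational point and at most seven singular fibres satisfies weak approximation at all odd places where its discriminant has valuation at most one. This bound on the valuation is optimal. It follows that every surface with two conic fibrations and a rational point satisfies weak weak approximation, and that del Pezzo surfaces of degree one or two with a conic fibration and a rational point satisfy weak approximation at all odd places of good reduction.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Once a variety $X$ over a number field $k$ is known to have many rational points, one would like to know how they are distributed among its local points. We say that $X$ satisfies \emph{weak approximation at} a set of places $T$ if $X(k)$ is dense in $\prod_{v\in T}X(k_v)$, and \emph{weak weak approximation} if this holds for some $T$ with finite complement. By a theorem of Colliot-Th\'el\`ene and Ekedahl \cite[Thm.~3.5.7]{Ser}, weak weak approximation implies the Hilbert property, i.e.\ that $X(k)$ is not thin. The conjecture of Colliot-Th\'el\`ene and Sansuc, that the rational points of a geometrically rational surface are dense in its Brauer--Manin set, predicts the following more precise statement.

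\begin{conjecture}\label{conj}
A smooth projective geometrically rational surface over a number field which has a rational point satisfies weak approximation at its places of good reduction.
\end{conjecture}

For conic bundles with at most five singular geometric fibres, density in the Brauer--Manin set is known through work of Colliot-Th\'el\`ene, Sansuc, Swinnerton-Dyer, Salberger and Skorobogatov \cite{CSS,CT,SS}. With more singular fibres it is known under Schinzel's hypothesis \cite[\S14.2]{CTS} and in special cases, for instance over $\QQ$ when all singular fibres lie above rational points \cite{BMS}. Swinnerton-Dyer \cite{SD} studied weak approximation at good places for cubic surfaces.

For six or seven singular fibres, Koll\'ar and Mella \cite{KM} proved that a rational point implies unirationality. Streeter \cite[Thm.~1.2]{Str} proved the Hilbert property, over any Hilbertian field of characteristic zero, for surfaces with two conic fibrations and a rational point on a smooth fibre. Over number fields, Demeio and Streeter \cite[Thm.~1.1]{DS} upgraded this to weak weak approximation, provided that no point is singular on a fibre of both fibrations. Demeio, Streeter and Winter \cite{DSW} proved weak weak approximation for del Pezzo surfaces of degree two with a sufficiently general rational point; see also \cite{Gao}. These results do not identify the places which have to be removed.

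\subsection{Results}
The singular fibres of a conic bundle $X\to\PP^1$ lie above the zeros of a binary form $\Delta$. For a finite place $v$, let $d_v(X)$ be the least value of $\ord_v(\disc\Delta)$ over all integral models at $v$ (Definition \ref{model}). Thus $d_v(X)=0$ when the conic bundle has good reduction. Our main result is the following.

\begin{theorem}\label{thm1}
Let $X$ be a conic bundle over a number field $k$ with at most seven singular geometric fibres and with $X(k)\neq\emptyset$. Let $\Sigma$ consist of the places above $2$, the finite places with $d_v(X)\geq2$, and the real places at which $X(k_v)$ is disconnected. Then $X(k)$ is dense in $\prod_{v\notin\Sigma}X(k_v)$.
\end{theorem}

There is no generality assumption on $X$ and no lower bound on the size of the residue fields. With seven singular fibres, $X(k)\neq\emptyset$ is automatic \cite[Thm.~7]{KM}. The theorem becomes false if $d_v(X)\geq2$ is replaced by $d_v(X)\geq3$ (Example \ref{sharp}).

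In particular, we obtain the following strengthening of \cite[Thm.~1.2]{Str} over number fields and of \cite[Thm.~1.1]{DS}.

\begin{theorem}\label{thm2}
Let $X$ be a smooth projective surface over a number field $k$ with $X(k)\neq\emptyset$.
\begin{enumerate}[label=(\alph*)]
\item If $X$ has two conic fibrations whose fibres have non-zero intersection product, then $X$ satisfies weak weak approximation.
\item If $X$ is a del Pezzo surface with a conic fibration, then $X$ satisfies weak approximation at the set of all finite places $v\nmid2$ where it extends to a smooth family of del Pezzo surfaces over $\OO_v$.
\end{enumerate}
\end{theorem}

The proof also covers some places in $\Sigma$ (Proposition \ref{mainprop}). This gives weak approximation at all places for surfaces such as the following.

\begin{theorem}\label{thm3}
Let $M\equiv1\pmod{70}$ be an integer and put $m=M/1792$. The surface
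\[
y^2-tz^2=(1-t)^7+m^2-1
\]
is birational over $\QQ$ to a conic bundle whose seven singular fibres are Galois conjugate. This conic bundle is not $\QQ$-rational, and it satisfies weak approximation at the set of all places.
\end{theorem}

Restricting to lines in the base gives a result in higher dimension.

\begin{theorem}\label{thm4}
Let $Y\to\PP^d$, $d\geq2$, be a conic bundle over a number field whose discriminant is a smooth hypersurface of degree $n$, where $2\leq n\leq7$. Suppose that $Y$ has a rational point on a smooth fibre. Then $Y$ satisfies weak approximation at the set of finite places $v$ such that $\FF_v$ has characteristic greater than $7$ and more than $91$ elements, and $Y$ extends to a conic bundle over $\PP^d_{\OO_v}$ with discriminant smooth over $\OO_v$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} falls short of Conjecture \ref{conj} for these surfaces at the places above $2$. Proposition \ref{mainprop} covers a good place $v\mid2$ provided that no fibre above $\PP^1(\FF_v)$ is a pair of conjugate lines. We do not prove density in the whole Brauer--Manin set.
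\end{remark}

We do not propagate points along two fibrations as in \cite{Str,DS}. A general conic bundle with seven singular fibres has a distinguished rational point, the base point of its anticanonical pencil, which is also the starting point of \cite{KM}. We move this point by elementary transformations, written as neighbours of quadratic lattices in the sense of Kneser \cite{Kne}. Over a local field, it can be moved into a given fibre as soon as a certain curve of genus three splits the generic conic, and this can be tested by Lichtenbaum's duality. We then approximate the centres of the local transformations by Salberger's method \cite{Sal}. The idea of passing through zero-cycles of large degree in order to approximate rational points is due to Salberger and Skorobogatov \cite{SS}.

\subsection{Conventions}
Ground fields have characteristic zero. We write $k$ for a number field, and $\OO_v$ and $\FF_v$ for the valuation ring and residue field of $k_v$ at a finite place. The coordinates on $\PP^1$ are $(s:t)$. We pass between binary forms and polynomials by setting $s=1$, and $\infty=(0:1)$. Over a non-archimedean local field, valuations are normalised and forms are evaluated at primitive integral coordinates.

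\begin{mydef}
A \emph{conic bundle} is a smooth projective surface $X$ with a morphism $\pi:X\to\PP^1$, the \emph{conic fibration}, whose fibres $X_p$ are plane conics. We write $n=8-K_X^2$ for the number of singular geometric fibres.
\end{mydef}

\section{Background}
Let $X$ be a conic bundle over a field $K$. It is the zero locus, in the bundle of lines of a rank three vector bundle $E$ on $\PP^1$, of a quadratic form $q:E\to\OO(\delta)$ with $\delta\in\{0,1\}$. Put
\[
B(x,y)=q(x+y)-q(x)-q(y),\qquad \Delta=\tfrac12\det B.
\]
Then $\Delta$ is a separable binary form of degree $n=3\delta-2\deg E$. It is a polynomial with integer coefficients in the coefficients of $q$.

\begin{mydef}\label{model}
A \emph{model} of $X$ at a finite place $v$ is a line bundle valued quadratic form on a rank three vector bundle over $\PP^1_{\OO_v}$ which defines $X_{k_v}\to\PP^1_{k_v}$, for some choice of coordinates on the base. When a model is fixed, $\Delta$ denotes its associated binary form over $\OO_v$.
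\end{mydef}

Let $A$ be the \'etale $K$-algebra of the scheme $\Delta=0$, and let $\theta\in\PP^1(A)$ be the tautological point. The components of the singular fibres define a quadratic \'etale algebra $L=A[\sqrt a]$ with $a\in A^*$. Let $\alpha\in\Br K(t)$ be the class of the generic fibre. Its residues at the zeros of $\Delta$ are given by $a$, and it is unramified elsewhere. Hence, if $a$ is a square and some smooth fibre has a $K$-point, then $\alpha=0$.

\begin{mydef}
Let $G$ be a non-zero binary form over $K$ of even degree, coprime to $\Delta$. We call $G$ \emph{soluble} if $X_\tau$ has a $K(\tau)$-point for every zero $\tau$ of $G$. We call $G$ \emph{normic} if $G(\theta)\in A^*/A^{*2}$ is a norm from $L$.

We say that a non-zero form $f$ of even degree \emph{splits} $X$ if $\alpha$ vanishes over $K(t)(\sqrt f)$.
\end{mydef}

\begin{theorem}[{\cite[Cor.~8]{KM}}]\label{KM}
If $n\leq7$ and $X(K)\neq\emptyset$, then $X$ is $K$-unirational. In particular, infinitely many fibres have a $K$-point.
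\end{theorem}

\begin{lemma}\label{duality}
Let $K$ be $\RR$ or a $p$-adic field, and let $f$ be a separable form of positive even degree divisible by $\Delta$. Suppose that, for every finite extension $K'/K$ and every $\tau\in\PP^1(K')$ with $X_\tau(K')=\emptyset$, the value $f(\tau)$ is not a non-zero square in $K'$. Then $f$ splits $X$.
\end{lemma}
\begin{proof}
Let $H$ be the smooth projective curve $w^2=f(s,t)$. As $H\to\PP^1$ ramifies above the zeros of $\Delta$, the pullback of $\alpha$ lies in $\Br H$. By hypothesis it vanishes at every closed point with $w\neq0$, and so, by continuity of evaluation, at every closed point. An element of $\Br H$ with this property is zero, by theorems of Lichtenbaum \cite{Lic} in the $p$-adic case and Witt \cite{Wit} in the real case.
\end{proof}

We also need a version of Salberger's approximation argument for zero-cycles \cite{Sal}, which we prove in the form required here.

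\begin{lemma}\label{salberger}
Let $X$ be a conic bundle over $k$ such that $X_\infty$ is smooth and has a $k$-point. Let $S$ be a finite set of places and let $N\geq n$ be even. For $v\in S$, let $G_v\in k_v[t]$ be separable, soluble and normic of degree $N$. Then there is a separable soluble $G\in k[t]$ of degree $N$ arbitrarily close to $G_v$ for all $v\in S$.
\end{lemma}
\begin{proof}
We may enlarge $S$. Indeed, at a new place choose $p\in k_v$ with $X_p$ smooth and $X_p(k_v)\neq\emptyset$, and let $G_v$ be monic with $N$ distinct roots in $k_v$ close to $p$. It is soluble, and $G_v(\theta)$ is a square. We may therefore assume that $S$ contains the places above $2$ and $\infty$, that $q$ is defined over the $S$-integers, and that $a$, $\disc\Delta$ and the leading coefficient of $\Delta$ are $S$-units. We may also assume that, modulo each prime of $A$ outside $S$, the fibre at $\theta$ consists of two distinct lines whose field of definition is generated by $\sqrt a$.

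Choose a place $v_0\notin S$ which splits completely in every factor of $L$. Then $\alpha=0$ over $k_{v_0}(t)$. By strong approximation, the ring $R$ of $(S\cup\{v_0\})$-integers is dense in $\prod_{v\in S}k_v$. Put $R_A=R[t]/(\Delta)$ and write $G_v(\theta)=x_v^2-ay_v^2$. Choose $y\in R_A\cap A^*$ close to the $y_v$, and then $x\in1+yR_A$ close to the $x_v$. Dividing $G_v$ by $\Delta$ and approximating the quotient, we find $G\in R[t]$ of degree $N$, close to the $G_v$, with
\[
G(\theta)=x^2-ay^2.
\]
If the approximation is close enough, $G$ is separable and coprime to $\Delta$.

Let $\tau$ be a zero of $G$, and let $w$ be a place of $k(\tau)$ above a place $v$ of $k$. We claim that $X_\tau$ has a point at $w$. For $v\in S$ this follows from Krasner's lemma and the implicit function theorem, and for $v=v_0$ it is clear. For any other $v$, Hensel's lemma applies if $\tau$ does not reduce to a zero of $\Delta$. If it does, then $\theta\mapsto\tau$ defines a homomorphism $R_A\to\FF_w$ which kills $x^2-ay^2$. It does not kill both $x$ and $y$, so $a$ is a square in $\FF_w$. The reduction of $X_\tau$ is then a pair of distinct rational lines, and Hensel's lemma applies again. By the Hasse principle for conics, $G$ is soluble.
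\end{proof}

\section{Conic bundles of degree one}
Throughout this section $n=7$, so that $\delta=1$, $\deg E=-2$ and $\chi(E)=1$. Our aim is the following proposition.

\begin{proposition}\label{approx}
Let $X$ be a conic bundle over $k$ with $n=7$ and $X(k)\neq\emptyset$, and let $S$ be a finite set of places. For each $v\in S$, suppose that
\begin{enumerate}[label=(\alph*)]
\item every soluble form over $k_v$ has a normic scalar multiple;
\item we are given a linear form $\ell_v$ over $k_v$, coprime to $\Delta$, such that $-\Delta\ell_v$ splits $X_{k_v}$.
\end{enumerate}
Then there is a point of $\pi(X(k))$ arbitrarily close to the zero of $\ell_v$ for all $v\in S$.
\end{proposition}

We first work over an arbitrary field $K$. Let $V$ be the generic fibre of $E$, with its quadratic form $q:V\to K(t)$. A \emph{lattice} is a vector bundle $\Lambda$ of degree $-2$ with generic fibre $V$ such that $q$ maps $\Lambda$ to $\OO(1)$ and is non-degenerate away from the zeros of $\Delta$. Since $\chi(\Lambda)=1$, every lattice has a non-zero global section $\xi$, and $q(\xi)$ is a linear form.

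\begin{mydef}
A \emph{datum} for $\Lambda$ is a pair $(G,u)$, where $G\in K[t]$ is coprime to $\Delta$, and $u\in\Lambda(\mathbb{A}^1)$ is non-zero at each zero of $G$ and satisfies $q(u)\equiv0\bmod G^2$. The \emph{neighbour} $\Lambda_{G,u}$ agrees with $\Lambda$ away from the zeros of $G$, and its module of sections over $\mathbb{A}^1$ is
\begin{equation}\label{neighbour}
G^{-1}\{x\in\Lambda(\mathbb{A}^1):\ x\wedge u\equiv0\bmod G,\ \ B(x,u)\equiv0\bmod G^2\}.
\end{equation}
\end{mydef}

This depends only on $u$ modulo $G^2$. Over the completed local ring at a zero of $G$, Hensel's lemma gives a basis $u_1,u_2,u_3$ of $\Lambda$ with $u_1\equiv u\bmod G^2$, in which $q=x_1x_3+\varepsilon x_2^2$ for a unit $\varepsilon$. There we have
\begin{equation}\label{basis}
\Lambda_{G,u}=\langle G^{-1}u_1,\ u_2,\ Gu_3\rangle,
\end{equation}
so $\Lambda_{G,u}$ is a lattice. We will use three further facts.
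\begin{enumerate}[label=(N\arabic*)]
\item If $u$ is as in the definition but only satisfies $q(u)\equiv0\bmod G$, then it can be changed by a multiple of $G$ to give a datum. This is Hensel's lemma.
\item Locally at a zero of $G$, if $x$ is a unit multiple of $u$ modulo $G$ and $q(x)\equiv0\bmod G^2$, then $x/G\in\Lambda_{G,u}$. This is immediate from \eqref{basis}.
\item Taking neighbours successively for coprime $G$ and $G'$ amounts to taking one neighbour for $GG'$, by the Chinese remainder theorem.
\end{enumerate}

\begin{lemma}\label{rigid}
Let $K$ be a local field, and suppose that $X_\infty$ is smooth and has a $K$-point. Let $\ell\in K[t]$ have degree one and be coprime to $\Delta$, and suppose that $-\Delta\ell$ splits $X$. For every sufficiently large $N$, there is a datum $(G,u)$ for $E$ with $\deg G=N$ such that $H^0(E_{G,u})$ is spanned by a single section $\xi$, with $q(\xi)=\ell$.
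\end{lemma}
\begin{proof}
\emph{Step 1: a neighbour of $E$ has a section with value $\ell$.} We first check that $q$ represents $\ell$ over $K(t)$. This is clear if $q$ is isotropic. Otherwise, since $q$ becomes isotropic over $K(t)(\sqrt{-\Delta\ell})$, we have $q\cong\langle b,b\Delta\ell,c\rangle$ for some $b$ and $c$ \cite[Thm.~VII.3.1]{Lam}. Comparing determinants gives $c=\ell$ modulo squares.

The quadric $q(\xi)=\ell$ is thus rational over $K(t)$, and so satisfies weak approximation. It has a solution in the completion of $E$ at $\infty$, since $q$ contains a unimodular hyperbolic plane there. At a zero of $\Delta$, write $q=q_2\perp\langle b\rangle$ over the completed local ring, with $q_2$ unimodular and $b$ a uniformiser. If $q_2$ is isotropic, there is again an integral solution. If not, then $q_2$ takes values of even valuation, and every vector with integral value is itself integral. We may therefore choose $\xi\in V$ with $q(\xi)=\ell$ which is regular, as a section of $E$, at $\infty$ and at the zeros of $\Delta$. Let $G$ be its denominator and $u=G\xi$. Then $(G,u)$ is a datum and $\xi\in H^0(\Lambda)$, where $\Lambda=E_{G,u}$.

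\emph{Step 2: we may assume that $h^0(\Lambda)=1$.} Suppose that $h^0(\Lambda)\geq2$ and choose $y\in H^0(\Lambda)\setminus K\xi$. The section $\xi$ vanishes nowhere, because $q(\xi)$ has no double zero. Hence $y\notin K(t)\xi$, and $B(y,\cdot)$ is non-zero on the plane $\xi^\perp\subset V$. Also $h^1(\Lambda)\geq1$, so Serre duality gives a non-zero map $\varphi:\Lambda\to\OO(-2)$. We have $\varphi(\xi)\in H^0(\OO(-2))=0$, so $\varphi$ is non-zero on $\xi^\perp$ as well.

The binary form $q|_{\xi^\perp}$ has discriminant $-\Delta\ell$, so it is anisotropic. The kernels of $B(y,\cdot)$ and $\varphi$ on $\xi^\perp$ are therefore non-isotropic lines, and this remains true in the fibre of $\Lambda$ at all but finitely many $\tau\in K$. Since $\Delta\ell$ has a simple zero in $K$, there are infinitely many $\tau\in K$ for which $-\Delta(\tau)\ell(\tau)$ is a non-zero square. We can thus choose $\tau$ with $G(\tau)\Delta(\tau)\neq0$ and a vector $x$ in the fibre at $\tau$ such that
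\[
q(x)=0,\qquad B(\xi(\tau),x)=0,\qquad B(y(\tau),x)\neq0,\qquad \varphi(x)\neq0.
\]
Let $\Lambda'$ be the neighbour of $\Lambda$ given by $t-\tau$ and $x$, using (N1). A global section $\sigma$ of $\Lambda'$ is a section of $\Lambda$ with at most a simple pole at $\tau$, with residue in $Kx$. As $\varphi(\sigma)\in H^0(\OO(-1))=0$, this residue is zero. By \eqref{basis},
\[
H^0(\Lambda')=\{\sigma\in H^0(\Lambda):B(\sigma(\tau),x)=0\}.
\]
This space contains $\xi$ but not $y$. We repeat the process and apply (N3).

\emph{Step 3: adjusting the degree.} Now let $\Lambda=E_{G,u}$ satisfy $H^0(\Lambda)=K\xi$. For large $j$ the bundle $\Lambda(j)$ is globally generated. A general section $w$ of it vanishes nowhere, and $G'=q(w)$ is a polynomial of degree exactly $2j+1$ coprime to $G\Delta$. Let $\Lambda'$ be the neighbour of $\Lambda$ given by $G'$ and $w$, and consider the reflection
\[
\rho(x)=x-B(x,w)w/G'.
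\]
It preserves $\Lambda$ away from the zeros of $G'$, including at $\infty$. At a zero of $G'$, the lattice $\Lambda$ is generated by vectors $x$ for which $B(x,w)$ is a unit. For these, (N2) applied to $G'\rho(x)$ gives $\rho(x)\in\Lambda'$. Thus $\rho(\Lambda)\subset\Lambda'$, and equality holds as the degrees agree. So $H^0(\Lambda')=K\rho(\xi)$ and $q(\rho(\xi))=\ell$. By (N3), we can in this way increase $\deg G$ by any sufficiently large odd number. Doing so once or twice, we reach every sufficiently large $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We may assume that $S\neq\emptyset$. By Theorem \ref{KM}, we may choose coordinates so that $X_\infty$ is smooth and has a $k$-point, and no $\ell_v$ vanishes at $\infty$. Fix open neighbourhoods $W_v$ of the zeros of the $\ell_v$. Fix an even $N\geq8$ for which Lemma \ref{rigid} applies at every $v\in S$.

Write $E=\bigoplus_{i=1}^3\OO(-e_i)$, so that $E(\mathbb{A}^1)=k[t]^3$. Let $Z$ be the $k$-scheme of data $(G,u)$ for $E$ with $\deg G=N$ and $\deg u_i<2N$. The projection $(G,u)\mapsto G$ is smooth, because the derivative $B(u,\cdot)$ of the equation $q(u)\equiv0\bmod G^2$ is surjective modulo $G^2$.

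Let $\Omega_v\subset Z(k_v)$ be the set of data such that, for every non-zero $\xi\in H^0(E_{G,u})$, the linear form $q(\xi)$ is non-zero and has its zero in $W_v$. It is non-empty by Lemma \ref{rigid}, and it is invariant under scaling $G$. It is also open. Indeed, the vectors $x=G\xi$ are the solutions of the congruences in \eqref{neighbour} in the fixed space of triples with $\deg x_i\leq N-e_i$. These are linear equations whose coefficients depend continuously on $(G,u)$. The pairs consisting of a datum and a line of solutions which violates our condition thus form a closed set. Its projection to $Z(k_v)$ is closed by compactness of projective space.

By smoothness, the image of $\Omega_v$ in the space of polynomials is open, so it contains a separable $G_v$. The accompanying vector $u$ shows that $G_v$ is soluble. By (a), we may scale $G_v$ to be normic. Lemma \ref{salberger} now gives a separable soluble $G\in k[t]$ lying in the image of $\Omega_v$ for all $v\in S$.

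The fibre $Z_G$ is smooth and geometrically irreducible, being geometrically an affine bundle over a product of $N$ punctured quadric cones. Since $G$ is soluble, $q$ has the form $x_1x_3+\varepsilon x_2^2$ over $k[t]/(G^2)$ in a suitable basis. The open subset of $Z_G$ where $x_1$ is invertible is isomorphic to an open subset of an affine space. So $Z_G$ satisfies weak approximation, and there is a datum $(G,u)$ over $k$ lying in every $\Omega_v$.

Choose a non-zero $\xi\in H^0(E_{G,u})$. The zero $p\in\PP^1(k)$ of $q(\xi)$ lies in every $W_v$. If $p$ is a zero of $G$, then $X_p(k)\neq\emptyset$ because $G$ is soluble. Otherwise $\xi(p)$ is an isotropic vector in the fibre of $E$. It is non-zero since $q(\xi)$ has a simple zero, and again $X_p(k)\neq\emptyset$.
\end{proof}

\section{Double conic bundles and del Pezzo surfaces}
We now describe places at which the hypotheses of Proposition \ref{approx} can be verified. Given a model at a finite place $v$ and a closed point $r\in\PP^1_{\FF_v}$, write $X_r$ for the conic over the residue field $\FF(r)$, and $\mathfrak m_r$ for the maximal ideal of $\PP^1_{\OO_v}$ at $r$. A bar denotes reduction modulo $v$.

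\begin{mydef}\label{admissible}
The point $r$ is \emph{split} if $X_r$ is smooth or is a pair of distinct lines defined over $\FF(r)$. It is \emph{inert} if $X_r$ is a pair of distinct conjugate lines, $\Delta\notin\mathfrak m_r^2$, and $\overline\Delta$ vanishes to order at most two at $r$. It is \emph{nodal} if it is inert, $\FF_v$-rational and a simple zero of $\overline\Delta$.

A place $v$ is \emph{admissible} if one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\alpha=0$ over $k_v(t)$;
\item $v$ is real and $X(k_v)$ is connected;
\item $v$ is finite and there is a model for which every closed point of $\PP^1_{\FF_v}$ is split or inert, with no nodal points if $v\mid2$.
\end{enumerate}
\end{mydef}

Theorem \ref{thm1} will follow from the next proposition.

\begin{proposition}\label{mainprop}
A conic bundle $X$ over $k$ with $n\leq7$ and $X(k)\neq\emptyset$ satisfies weak approximation at the set of admissible places.
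\end{proposition}

In the next three lemmas, $X$ is as in the proposition, $v$ is admissible and $K=k_v$. Let $U_v$ be the open set of points of $\pi(X(K))$ with smooth fibre.

In case (b), the complement $I$ of $\pi(X(\RR))$ in $\PP^1(\RR)$ is empty or an open arc. It contains no zero of $\Delta$, and its endpoints are exactly the real points whose fibre is a pair of conjugate lines.

In case (c), fix a model as in the definition. Let $K'/K$ be finite with residue field $\FF'$, and let $\tau\in\PP^1(K')$ have $\Delta(\tau)\neq0$ and reduce to the closed point $r$. Then
\begin{equation}\label{insoluble}
X_\tau(K')=\emptyset\iff r\text{ is inert and }[\FF':\FF(r)]\cdot\ord_{K'}\Delta(\tau)\text{ is odd.}
\end{equation}
Indeed, Hensel's lemma gives a point unless the reduction is a pair of conjugate lines over $\FF'$. In that case $X_\tau$ is given by $q_2\perp\langle b\rangle$, where $q_2$ is the norm form of the unramified quadratic extension of $K'$ and $\ord_{K'}b=\ord_{K'}\Delta(\tau)$.

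If $r\in\PP^1(\FF_v)$ is inert and a double zero of $\overline\Delta$, then $\Delta\notin\mathfrak m_r^2$ forces $\ord_K\Delta(p)=1$ for every $p\in\PP^1(K)$ reducing to $r$. It follows from \eqref{insoluble} that the image of $U_v$ in $\PP^1(\FF_v)$ is exactly the set of rational points which are split or nodal.

\begin{lemma}\label{normic}
Every soluble form $G$ over $K$ has a normic scalar multiple.
\end{lemma}
\begin{proof}
In case (a), the element $a$ is a square. In case (b), $G$ has constant sign on the closure of $I$, so one of $\pm G$ is normic.

In case (c), scale $G$ to be primitive. Consider a field factor $A_i$ of $A\otimes K$, whose point $\theta_i$ reduces to $r$. If $r$ is split, then $X_{\theta_i}$ has a smooth $A_i$-point, so $a$ is a square in $A_i$. Suppose that $r$ is inert. As $\Delta\notin\mathfrak m_r^2$, the local ring of the divisor $\Delta=0$ at $r$ is regular. It is therefore the valuation ring of $A_i$, which has residue field $\FF(r)$. Computing the intersection number at $r$ of the divisors $G=0$ and $\Delta=0$ on each of them in turn gives
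\[
\ord_{A_i}G(\theta_i)=\sum_\tau[\FF_\tau:\FF(r)]\ord_{K(\tau)}\Delta(\tau).
\]
Here $\tau$ runs, with multiplicity, over the zeros of $G$ reducing to $r$, regarded as closed points of $\PP^1_K$, and $\FF_\tau$ is the residue field of $K(\tau)$. Each term is even by \eqref{insoluble}. Since $A_i(\sqrt a)/A_i$ is unramified, $G(\theta_i)$ is a norm.
\end{proof}

For $p\in\PP^1(K)$, let $\ell_p$ be a linear form vanishing at $p$, chosen primitive in case (c).

\begin{lemma}\label{seven}
If $n=7$ and $p\in U_v$, then a scalar multiple of $f=\Delta\ell_p$ splits $X_K$.
\end{lemma}
\begin{proof}
Case (a) is trivial. In case (b), one of $\pm f$ is negative on $I$, and Lemma \ref{duality} applies.

In case (c), we find a unit $c$ such that $cf(\tau)$ is a non-square in $K'$ whenever $X_\tau(K')=\emptyset$. If such a $\tau$ does not reduce to $\overline p$, then $f(\tau)$ has odd valuation by \eqref{insoluble}, and any unit will do. If it does, then $\overline p$ is nodal, so $v\nmid2$, and $[\FF':\FF_v]$ is odd. Choose integral coordinates in which the zero of $\Delta$ lifting $\overline p$ is $t=0$. Then
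\[
f=t(t-p)g(t),\qquad g\in\OO_v[t],\quad g(0)\in\OO_v^*.
\]
By \eqref{insoluble}, $\ord_{K'}\tau$ is odd, while $\ord_Kp$ and hence $\ord_{K'}p$ are even. If $\ord_{K'}\tau>\ord_{K'}p$, then $f(\tau)$ has odd valuation. If $\ord_{K'}\tau<\ord_{K'}p$, then $f(\tau)=g(0)$ modulo squares. Choose $c$ so that $cg(0)$ is a non-square in $\FF_v$. It remains a non-square in $\FF'$, and Lemma \ref{duality} applies.
\end{proof}

When $n=6$, we call two distinct points $p,p'\in U_v$ \emph{linked} if a scalar multiple of $\Delta\ell_p\ell_{p'}$ splits $X_K$.

\begin{lemma}\label{six}
If $n=6$, then for any two points of $U_v$, possibly equal, there is a non-empty open subset of $U_v$ all of whose points are linked to both.
\end{lemma}
\begin{proof}
In cases (a) and (b), any two distinct points are linked, as in the previous proof. In case (c), let $p\neq p'$ lie in $U_v$ and put $f=\Delta\ell_p\ell_{p'}$. We again seek a unit $c$ such that $cf(\tau)$ is a non-square whenever $X_\tau(K')=\emptyset$. Conditions on $c$ arise only from those of $\overline p,\overline{p}'$ which are nodal. If at most one of them is nodal, the previous proof shows that $p$ and $p'$ are linked.

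Suppose that $\overline p=\overline{p}'$ is nodal. In coordinates as before, $f=t(t-p)(t-p')g(t)$ with $g(0)$ a unit. The valuations of $p$ and $p'$ are even, say $\ord_Kp\leq\ord_Kp'$. For $\tau$ of positive odd valuation, $f(\tau)$ has odd valuation unless
\[
\ord_{K'}p<\ord_{K'}\tau<\ord_{K'}p',
\]
in which case $f(\tau)=-pg(0)$ modulo squares. Choose $c$ so that $\sqrt{-cpg(0)}$ generates the unramified quadratic extension of $K$. This extension is not contained in $K'$, so $p$ and $p'$ are linked.

Suppose that $\overline p$ and $\overline{p}'$ are distinct nodal points. The previous proof gives one condition on the quadratic character of $\overline c$ at each of them. These agree, and so $p$ and $p'$ are linked, provided that
\begin{equation}\label{character}
\overline\Delta/(\overline\ell_p\overline\ell_{p'})\text{ has the same quadratic character at }\overline p\text{ and }\overline{p}'.
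\end{equation}

If some point of $\PP^1(\FF_v)$ is split, the points of $U_v$ reducing to it, other than the two given points, form the required open set. Otherwise every point of $\PP^1(\FF_v)$ is inert. Then $\#\FF_v+1\leq6$. Moreover $v\nmid2$, since $U_v\neq\emptyset$ implies that there is a nodal point. To test \eqref{character}, we move $\overline p$ and $\overline{p}'$ to $(1:0)$ and $(0:1)$.

If $\FF_v=\FF_5$, then $\overline\Delta$ is a scalar multiple of $st(s^4-t^4)$. Condition \eqref{character} holds because $-1$ is a square, so any two distinct points are linked.

If $\FF_v=\FF_3$, then $\overline\Delta=st(s^2-t^2)h$ for a quadratic form $h$, which is non-degenerate since $\overline\Delta$ has no triple zero. The nodal points are the rational points with $h\neq0$, and \eqref{character} says that $h(\overline p)=-h(\overline{p}')$. The form $h$ takes both values $1$ and $-1$. If it takes the same value at the reductions of the two given points, use a residue class where it takes the other value. If not, use the residue class of either given point. In both cases we remove the given points themselves.
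\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Let $S$ be a finite set of admissible places and let $x_v\in X(k_v)$ for $v\in S$. We may assume that $p_v=\pi(x_v)$ lies in $U_v$. It suffices to find $p\in\pi(X(k))$ close to every $p_v$. Indeed, $X_p\cong\PP^1_k$ then has local points close to the $x_v$, and it satisfies weak approximation.

If $n=7$, we apply Proposition \ref{approx}, whose hypotheses hold by Lemmas \ref{normic} and \ref{seven}.

Let $n=6$, and let $p_0\in\pi(X(k))$ have smooth fibre (Theorem \ref{KM}). Blowing up a rational point of $X_{p_0}$ gives a conic bundle with seven singular fibres, lying above the zeros of $\Delta\ell_{p_0}$. The components of the new singular fibre are rational, so hypothesis (a) of Proposition \ref{approx} still follows from Lemma \ref{normic}. Hence $\pi(X(k))$ approximates any collection of local points linked to $p_0$. By Lemma \ref{six}, there are non-empty open sets $W_v\subset U_v$ of points linked to both $p_0$ and $p_v$. We obtain $p_1\in\pi(X(k))$ lying in every $W_v$. Each $p_v$ is linked to $p_1$, so the same argument with $p_1$ in place of $p_0$ gives $p$.

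If $n\leq5$, then $X(k)$ is dense in the Brauer--Manin set \cite{CSS,CT,SS}; see the summary in \cite[\S1]{BMS}. Taking a fixed rational point at the places outside $S$, we need only check that each class in $\Br X$ is constant on $X(k_v)$ for $v\in S$. Assume that $X_\infty$ is smooth. Modulo constants, every class has the form $\Cor_{A'/k}(a,t-\theta)$, where $A'$ is a direct factor of $A$ and $N_{A'/k}(a)$ is a square \cite[\S11.3]{CTS}. For $p,p'\in U_v\setminus\{\infty\}$, Lemma \ref{normic} shows that $(p-\theta)(p'-\theta)$ is a norm from $L\otimes k_v$ times some $c\in k_v^*$. The values of the class above $p$ and $p'$ thus differ by $(N_{A'/k}(a),c)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $n\leq3$, then $X$ is rational, so assume that $n\geq4$. Complex places are admissible by Tsen's theorem. It remains to show that a finite place $v\nmid2$ is admissible if some model has $\ord_v(\disc\Delta)\leq1$. After an unramified extension, move a given zero $r$ of $\overline\Delta$ to $t=0$, and write $\Delta=\sum c_it^i$. The universal discriminant lies in each of the ideals $(c_0,c_1^2)$ and $(c_0,c_1,c_2)^2$. Hence $\Delta\notin\mathfrak m_r^2$, and $\overline\Delta$ vanishes to order at most two at $r$. The first property implies that $q$ has rank at least two at $r$. So $r$ is split or inert.
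\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For (a), contract components of the fibres of the first fibration until it is relatively minimal. By a theorem of Iskovskikh \cite[Thm.~1.6]{Isk67} (see also \cite{Isk96}), every birational map from a relatively minimal conic bundle with $K_X^2\leq0$ to a conic bundle respects the fibrations. The second fibration therefore forces our relatively minimal model to have $n\leq7$. Now apply Theorem \ref{thm1} and the birational invariance of weak weak approximation.

For (b), let $\mathcal X$ be a smooth family of del Pezzo surfaces over $\OO_v$ extending $X$. The class $C$ of a fibre extends to $\mathcal X$. Specialisation identifies the geometric Picard lattices, and with them the canonical and exceptional classes. So on the special fibre $C$ is nef, with $C^2=0$ and anticanonical degree two. It thus has $h^0=2$ and $h^1=0$ there, and defines a conic fibration. By cohomology and base change, $\pi$ extends to a conic bundle $\mathcal X\to\PP^1_{\OO_v}$. Its special fibre is smooth, so $\overline\Delta$ is separable and $d_v(X)=0$. As $n=8-K_X^2\leq7$, Theorem \ref{thm1} applies.
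\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Define a quintic form $h$ by $(s-t)^7-s^7+t^7=sth(s,t)$. Substituting $m+ty$ for $y$ and $t^3+z$ for $z$, and dividing by $t$, shows that the surface is birational to the conic bundle $X$ defined by
\[
q=ty^2-sz^2+2x(ms^3y-t^3z)-h(s,t)x^2.
\]
Here $\Delta=4\big((s-t)^7+(m^2-1)s^7\big)$ and $a=\theta$. The fibre $X_\infty$ is $y^2=2xz$.

Modulo a prime $p\nmid14$, the only possible multiple zero of $\Delta$ is $t=1$. There $q$ restricts to $y^2-z^2$ on $x=0$, so this point is split. Hence $p$ is admissible.

For the other places, write a root of $\Delta$ as $\theta=1-\rho$ with $\rho^7=1-m^2$. Then
\[
\theta^7=m^2(1-m^{-2})(1-\rho^{-1})^7.
\]
With $\ord_p(p)=1$, we have $\ord_2(\rho^{-1})=16/7>2$ and $\ord_7(\rho^{-1})=2/7>0$. It follows that $\theta$ is a square in $\QQ_p(\theta)$ for $p=2,7$. The unique real root $\theta$ is positive. So $\alpha=0$ at $2$, $7$ and $\infty$, and every place is admissible.

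Finally, $\Delta$ is irreducible over $\QQ_7$ because $\ord_7\rho=-2/7$. Modulo $5$ it has the simple root $3$, which is not a square. So $\theta$ is not a square in $\QQ(\theta)$, and $X$ is relatively minimal. A relatively minimal conic bundle with $K_X^2\leq4$ is not rational \cite{Isk96}.
\end{proof}

\begin{example}\label{sharp}
Places with $d_v(X)=2$ cannot in general be removed from $\Sigma$. Let $X$ be the conic bundle $y^2-17z^2=\Delta_1\Delta_2x^2$ over $\QQ$, where
\[
\Delta_1=s(s+17t),\qquad \Delta_2=t^4-17st^3+17s^3(s+17t).
\]
The resultant of these forms is $\pm290$, and each is separable modulo $5$ and modulo $29$. Hence $d_5(X),d_{29}(X)\leq2$.

The class $\beta=(17,\Delta_1/s^2)=(17,\Delta_2/s^4)\in\Br X$ vanishes on $X(\QQ_v)$ for all $v\neq5,29$. This is clear when $17$ is a square in $\QQ_v$, which includes $v=2,\infty$. At $17$, one of $\Delta_1\equiv s^2$ and $\Delta_2\equiv t^4$ is a unit square. At the remaining primes, one of $\Delta_1$ and $\Delta_2$ is a unit.

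The nodes of the fibres above $(0:1)$ and $(-17:1)$ are rational points, at which $\beta$ equals $0$ and $(17,290)$ respectively. The latter class is non-zero at $5$ and at $29$. By reciprocity, no rational point is close to the first node at $5$ and to the second at $29$. So $X(\QQ)$ is not dense in $X(\QQ_5)\times X(\QQ_{29})$.
\end{example}

\section{Conic bundles over projective space}
A conic bundle over $\PP^d$ is, as before, the zero locus of a line bundle valued quadratic form on a rank three vector bundle. We write $\Delta$ for the form defining its discriminant.

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $S$ be a non-empty finite set of places as in the statement. Let $y_v\in Y(k_v)$ lie above $p_v\in\PP^d(k_v)$ for $v\in S$; we may assume that $\Delta(p_v)\neq0$. Let $p_0\in\PP^d(k)$ be the image of the given rational point.

Fix $v\in S$ and $x\in\PP^d(\FF_v)$. The hypersurface $\overline\Delta=0$ is smooth of degree at least two, so its projection from $x$ is generically finite, of degree $n$ or $n-1$. This degree is less than the characteristic, so the projection is separable, and a general line through $x$ meets the hypersurface transversally. The discriminant of the binary form $\overline\Delta(sx+tr)$ is therefore a non-zero form $D_x(r)$ in $r$, of degree $n(n-1)$. The product $\overline\Delta D_{\overline p_0}D_{\overline p_v}$ has degree at most $91<\#\FF_v$, so it is non-zero at some $r_v\in\PP^d(\FF_v)$.

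Choose $r\in\PP^d(k)$ reducing to $r_v$ for all $v\in S$. The fibre $Y_r$ has a $k_v$-point for each such $v$. The restriction of $Y$ to the line through $p_0$ and $r$ is a conic bundle surface with $n$ singular fibres, a rational point, and good reduction at every $v\in S$. By Theorem \ref{thm1}, it has a rational point whose image $p_1$ reduces to $r_v$ for all $v\in S$.

Now choose $p\in\PP^d(k)$ close to every $p_v$, so that $Y_p$ has local points close to the $y_v$. The restriction of $Y$ to the line through $p_1$ and $p$ again has a rational point and good reduction at every $v\in S$. A second application of Theorem \ref{thm1} gives a rational point close to every $y_v$.
\end{proof}

\end{document}
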